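# Almost short-range potentials without absolutely continuous spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $d\ge4$ there is a smooth potential with $0\le V(x)\le C|x|^{-1}(\log|x|)^{C}$ at infinity for which $-\Delta+V$ has purely singular continuous spectrum. Thus the short-range exponent $1$ is the exact threshold for the stability of absolutely continuous spectrum. In dimensions $2$ and $3$ we obtain the exponents $2/3$ and $5/6$, so the one-dimensional threshold $1/2$ fails in every dimension $d\ge2$.

## 1. Introduction

Scattering theory rests on the stability of the absolutely continuous (a.c.) spectrum. Cherednichenko, Kiselev and Silva [CKS] construct wave operators for a family of extensions of a symmetric operator, under a compactness condition on the characteristic function of a dissipative member of the family. They point out that standard multidimensional problems lie outside their framework. We address the basic multidimensional question: for which $\gamma$ does the bound
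$$|V(x)|\le C(1+|x|)^{-\gamma}\tag{1.1}$$
force $H_V=-\Delta+V$ on $L^2(\mathbb R^d)$ to have a.c. spectrum?

**Known results.**

- For $\gamma>1$ the wave operators exist and are complete (Kato, Kuroda, Agmon; see [A]).
- For $d=1$ the threshold is $1/2$. The a.c. spectrum survives for $\gamma>1/2$ [CK, R], and even for $V\in L^2$ [DK]. It can disappear for $\gamma\le1/2$ [KLS].
- Simon [S2] conjectured that $\int V^2(1+|x|)^{1-d}dx<\infty$ suffices in all dimensions. This would cover all $\gamma>1/2$. Positive results are known under additional oscillation or regularity assumptions [D1, LNS2, P]. Denisov's survey [D2] records that under (1.1) alone nothing was known even for $\gamma$ close to $1$.
- Becker and Yang [BY] recently disproved Simon's conjecture. For $d\ge2$ and $\sigma<1/3$ they construct a bounded $V\ge0$ with $\int V^2|x|^{1-d+\sigma}dx<\infty$ and pure point spectrum. They focus waves onto strong barriers of small angular measure, and their theorem gives no pointwise decay.

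To my knowledge, the question was open for every $\gamma\in(1/2,1)$ and every $d\ge2$.

**New results.** Put
$$\gamma_d=\min\Big\{1,\frac{d+2}{6}\Big\},\qquad \omega(x)=\frac{\log^{200}(2+|x|)}{(2+|x|)^{\gamma_d}} .$$
Let $X$ be the set of smooth $V\ge0$ with $V/\omega\to0$ at infinity. It is complete in the metric
$$\sup\frac{|V-V'|}{\omega}+\sum_{m\ge1}2^{-m}\min\{1,\|V-V'\|_{C^m(|x|\le m)}\}.$$

**Theorem 1.** *Let $d\ge2$. For a dense $G_\delta$ set of $V\in X$, the spectrum of $H_V$ is $[0,\infty)$ and is purely singular continuous.*

For these potentials no nonzero bounded operator intertwines $e^{it\Delta}$ with $e^{-itH_V}$. In particular, there are no modified wave operators of any kind.

**Corollary 2.** *Let $d\ge4$. For bounded continuous $V\ge0$, consider the conditions*
$$V\le C(1+|x|)^{-\gamma},\qquad \int V^2(1+|x|)^{1-d+\sigma}dx<\infty,\qquad V\in L^p .$$
*Each implies that the a.c. spectrum is $[0,\infty)$ when, respectively, $\gamma>1$, $\sigma>1$, $1\le p<d$. There is a single $V$ without a.c. spectrum that satisfies them for all $\gamma<1$, $\sigma<1$ and $p>d$.*

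*Proof.* In the first range, Hölder's inequality gives $\int V(1+|x|)^{1-d}dx<\infty$. For bounded continuous $V\ge0$ this preserves the a.c. spectrum ([DKu]; see also [LNS1] and [D2, §5]). The second assertion follows from Theorem 1. ∎

I do not know whether the exponents $2/3$ and $5/6$ are optimal for $d=2,3$. The power of the logarithm has not been optimized.

**Idea of the proof.** A radial potential of length $r$ can reflect a band of wave numbers of width $\delta$ if its height is about $\sqrt{\delta/r}$. For $\delta\approx1$ this gives the one-dimensional threshold.

We first use a binary tree of weak gratings to send different wave numbers into different channels. At radius $r$, a channel carrying a band of width $\delta$ needs width $\sqrt r$ in every transverse direction, and width $\sqrt{r/\delta}$ in one of them. There is room for $1/\delta$ such channels when $\delta\ge r^{-(d-1)/3}$. For $d\ge4$ we can therefore reach $\delta\approx1/r$. Each channel ends in its own weak reflector, and time reversal returns the wave to its source.

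Several ingredients are borrowed:

- Section 2 uses Simon's Baire category method [S1] and spectral averaging [SW]. As in [CKS], a self-adjoint family is controlled through one dissipative member.
- Section 4 is a rigorous form of the coupled-wave theory of holograms [Ko], combined with adiabatic passage [Ka].
- Section 5 uses the polynomial approximation idea of ensemble control [LK] and a conjugation limit as in [DN].
- Compactly supported approximate solutions, and reflectors made of periodic pieces, are also used in [BY].

**Conventions.** Put $n=d-1$ and $\hat x=x/|x|$. Fix an interval $I=[k_-,k_+]\subset(0,\infty)$ with $k_+\le\frac32k_-$. Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $d$ and $I$, unless a subscript indicates otherwise. Inner products are linear in the first argument. In integrals involving $\Gamma^{-1}$ we set $0/0=0$.

## 2. Reduction to the construction of a mirror

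The following proposition is proved in Sections 3–7.

**Proposition 3.** *Let $0<\varepsilon<1$. For arbitrarily large $\rho$ there exist a measurable set $I'\subset I$ with $|I\setminus I'|\lesssim\varepsilon$, a measurable function $\zeta:I'\to\mathbb R$, and bounded compactly supported functions $\Gamma\ge0$ and $W_a\ge0$, $a\in[0,\pi/k_-]$, with the following properties.*

*(i) $W_a+\Gamma\le\varepsilon\omega$. Moreover $W_a=0$ for $|x|<2\rho$, $\Gamma=0$ for $|x|<\rho$, and $\Gamma=\varepsilon/\rho$ for $\rho<|x|<2\rho$.*

*(ii) For every $k\in I'$, every $a$, and every $A$ with $\|A\|_{C^1(S^n)}\le1$, there is $u\in H^2(|x|>\rho)$ such that*
$$u=|x|^{-n/2}\tilde A(\hat x)\cos\big(k|x|+\zeta(k)-ka\big)\quad(\rho<|x|<2\rho),\qquad \|A-\tilde A\|_{L^2(S^n)}\lesssim\varepsilon,$$
*and*
$$\int_{|x|>\rho}\Big(\Gamma|u|^2+\Gamma^{-1}|(-\Delta+W_a-k^2)u|^2\Big)dx\lesssim\varepsilon.\tag{2.1}$$

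Fix $f\in C_c^\infty(\mathbb R^d)$. For bounded real $V$ and $\eta>0$, put
$$m_V(\eta)=\int_I\min\big\{1,\operatorname{Im}\langle(H_V-k^2-i\eta)^{-1}f,f\rangle\big\}\,dk .$$

**Lemma 4.** *Let $\Gamma\ge0$ be bounded and $\beta>0$. Suppose that for all $k\in I$ outside a set of measure at most $\beta$ there is $u\in H^2(\mathbb R^d)$ with*
$$\int\big(\Gamma|u|^2+\Gamma^{-1}|e|^2\big)\le\beta,\qquad e=(H_V-k^2)u-f .$$
*Then for every sufficiently small $\eta$ there is $t\in[0,1]$ with $m_{V+t\Gamma}(\eta)\lesssim\beta$.*

*Proof.* Let $\Gamma_\eta=\Gamma+\eta$ and $\psi=(H_V-k^2-i\Gamma_\eta)^{-1}f$. Then
$$(H_V-k^2-i\Gamma_\eta)(\psi-u)=i\Gamma_\eta u-e.$$
Pairing with $\psi-u$ and taking imaginary parts gives $\|\Gamma_\eta^{1/2}(\psi-u)\|\le\|\Gamma_\eta^{1/2}u\|+\|\Gamma^{-1/2}e\|$. Hence
$$\operatorname{Im}\langle\psi,f\rangle=\|\Gamma_\eta^{1/2}\psi\|^2\le5(\beta+\eta\|u\|^2).$$

The function $F(t)=\langle(H_V+t\Gamma-k^2-i\eta)^{-1}f,f\rangle$ is bounded and analytic for $\operatorname{Im}t\le0$, and $\operatorname{Im}F\ge0$ there. Poisson's formula at $t=-i$ gives
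$$\int_0^1\operatorname{Im}F(t)\,dt\le2\pi\operatorname{Im}\langle\psi,f\rangle.$$
Since the integrand defining $m_V$ is at most $1$, it follows that $\limsup_{\eta\to0}\int_0^1m_{V+t\Gamma}(\eta)\,dt\lesssim\beta$. ∎

**Lemma 5.** *Let $V_0\in C_c^\infty$ be real and $\beta>0$. There are $C_0\ge1$ and a compact set $\mathcal K\subset I\times S^1$, whose complement has measure at most $\beta$, with the following property. If $(k,e^{2i\zeta})\in\mathcal K$, the equation $(H_{V_0}-k^2)u_0=f$ has a solution $u_0\in H^2_{\rm loc}$ satisfying, for $|x|\ge C_0$,*
$$u_0=|x|^{-n/2}A(\hat x)\cos(k|x|+\zeta)+u_1,\qquad\|A\|_{C^1}\le C_0,\qquad|u_1|+|\nabla u_1|\le C_0|x|^{-n/2-1}.$$

*Proof.* Let $B$ be a ball containing the supports of $V_0$ and $f$, and let $G_k=(-\Delta-k^2-i0)^{-1}$. For $g\in L^2(B)$,
$$G_kg=|x|^{-n/2}e^{ik|x|}(F_kg)(\hat x)+O(|x|^{-n/2-1}),$$
where $F_kg(\hat x)$ is a constant multiple of $\hat g(k\hat x)$. For smooth $b$, stationary phase shows that a suitable multiple $E_kb$ of $\int_{S^n}e^{-ikx\cdot\xi}b(\xi)\,d\xi$ satisfies
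$$E_kb=|x|^{-n/2}\big(e^{-ik|x|}b+e^{ik|x|}Pb\big)(\hat x)+O(|x|^{-n/2-1}),\qquad Pb(\hat x)=(-i)^nb(-\hat x).$$
In both standard expansions the gradient of the remainder obeys the same bound.

For $\mu^4\ne1$ put
$$G_{k,\mu}=G_k+E_k(\mu-P)^{-1}F_k.$$
Then $(-\Delta-k^2)G_{k,\mu}g=g$. With $b=(\mu-P)^{-1}F_kg$, the leading term of $G_{k,\mu}g$ is
$$|x|^{-n/2}b(\hat x)\big(e^{-ik|x|}+\mu e^{ik|x|}\big).$$
For $\mu=e^{2i\zeta}$ this has the required form, with $A=2e^{i\zeta}b$.

It remains to solve $(1+V_0G_{k,\mu})g=f$ in $L^2(B)$. The operator $V_0G_{k,\mu}$ is compact, norm continuous in $(k,\mu)$, and analytic in $\mu$, including at $\mu=\infty$. At infinity, $1+V_0G_k$ is invertible by the uniqueness of outgoing solutions (Rellich's theorem and unique continuation).

By the analytic Fredholm theorem, for each $k$ invertibility fails for at most countably many $\mu$. The good pairs therefore form an open set of full measure in $I\times S^1$. Take a large compact subset $\mathcal K$. All the estimates are uniform on it. ∎

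**Proof of Theorem 1.** For $j\in\mathbb N$, let $\mathcal O_j$ be the set of $V\in X$ such that $m_V(\eta)<1/j$ for some $\eta<1/j$. This set is open. We show that it is dense.

Compactly supported potentials are dense in $X$, so fix such a $V_0$. Take $\beta$ small and apply Lemma 5. Then apply Proposition 3 with $\varepsilon\le\beta/C_0^2$ and $\rho\ge\max\{C_0,1/\varepsilon\}$, where $\rho$ is so large that $V_0$ and $f$ are supported in $|x|<\rho$.

As $a$ runs over $[0,\pi/k_-]$, the point $e^{2i(\zeta(k)-ka)}$ goes round the circle a bounded number of times, with speed $2k$. By Fubini's theorem we can fix $a$ such that $k\in I'$ and $(k,e^{2i(\zeta(k)-ka)})\in\mathcal K$ for all $k$ outside a set of measure $O(\beta)$.

For such $k$, take $u_0$ and $A$ from Lemma 5. Let $u$ be $C_0$ times the function that Proposition 3 assigns to $A/C_0$. Let $\lambda$ be a radial cutoff at scale $\rho$, equal to $1$ near $|x|\le\rho$ and to $0$ near $|x|\ge2\rho$. Then $\tilde u=\lambda u_0+(1-\lambda)u$ satisfies
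$$(H_{V_0+W_a}-k^2)\tilde u-f=(1-\lambda)(-\Delta+W_a-k^2)u+[-\Delta,\lambda](u_0-u).$$
The commutator involves only radial derivatives. Its $L^2$ norm is $O(C_0\varepsilon\rho^{-1/2})$, and it is supported where $\Gamma=\varepsilon/\rho$. Thus Lemma 4 applies with $O(\beta)$ in place of $\beta$. For small $\beta$ we obtain $t\in[0,1]$ and $\eta<1/j$ with
$$m_{V_0+W_a+t\Gamma}(\eta)<1/j.$$

By strong resolvent convergence, this inequality survives a slight mollification of $W_a+t\Gamma$. The mollified function is nonnegative, is at most $2\varepsilon\omega$, and vanishes for $|x|<\rho/2$. Since $\varepsilon$ is arbitrarily small, $\mathcal O_j$ is dense.

If $V\in\bigcap_j\mathcal O_j$, Fatou's lemma gives $\operatorname{Im}\langle(H_V-k^2-i0)^{-1}f,f\rangle=0$ for a.e. $k\in I$. Now intersect over a countable $L^2$-dense set of $f$ and countably many intervals $I$ covering $(0,\infty)$. This gives a dense $G_\delta$ set of potentials without a.c. spectrum.

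By [S1, Theorem 1.1], the operators without eigenvalues form a $G_\delta$ set in any complete metric space of self-adjoint operators in which convergence implies strong resolvent convergence. In $X$ this set is dense, because it contains all compactly supported potentials. Finally, $V\ge0$ and $V\to0$ imply that the spectrum is $[0,\infty)$. ∎

## 3. Beams and devices

Write $x=(x',z)\in\mathbb R^n\times\mathbb R$, and put $y=x'/z$ for $z>0$. We use the identity
$$(-\Delta-k^2)(be^{i\Phi})=e^{i\Phi}\big[(|\nabla\Phi|^2-k^2)b-iT_\Phi b-\Delta b\big],\qquad T_\Phi b=2\nabla\Phi\cdot\nabla b+b\Delta\Phi.\tag{3.1}$$
The operator $T_{|x|}$ annihilates functions homogeneous of degree $-n/2$. The *beam with profile* $\alpha$ is
$$\Psi_k\alpha=z^{-n/2}\alpha(y)e^{ik|x|}.$$

All boxes $Q\subset\{|y|\le1\}$ have sides parallel to the axes. We use the normalized norms
$$\|\alpha\|_Q^2=\frac1{|Q|}\int|\alpha|^2dy,\qquad|u|_z^2=\frac1{|Q|}\int|u(x',z)|^2dx',$$
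so that $|\Psi_k\alpha|_z=\|\alpha\|_Q$.

A **device** over $Q$ on $[z_0,z_1]$ consists of a bounded potential $W\ge0$ supported in $\{y\in Q,\ z_0\le z\le z_1\}$ and a bounded function $\Gamma(z)\ge0$ on $[z_0,z_1]$. Its **size** is $\sup W+\sup\Gamma$, and its **loss** is $\int\Gamma\,dz$.

The device **sends $\alpha$ to $\beta$ at $k$, with phase $\vartheta$,** if there is a smooth $u$ on the slab $z_0\le z\le z_1$, supported in the cone over the interior of $Q$, such that

- $u=\Psi_k\alpha$ near $z=z_0$, and $u=e^{i\vartheta}\Psi_k\beta$ near $z=z_1$;
- $|u|_z\lesssim1$ and $|(-\Delta+W-k^2)u|_z\le\Gamma(z)$.

Devices on consecutive slabs can be concatenated. Losses and phases add, and the constant in $|u|_z\lesssim1$ does not grow. All phases constructed below are measurable in $k$.

For large $M$, fix a smooth $\varphi_M:\mathbb R\to[0,1]$ that is supported in $[1/M,1-1/M]$, equals $1$ on $[2/M,1-2/M]$, and satisfies $|\varphi_M^{(j)}|\lesssim M^j$ for $j\le3$. Let $\chi_{Q,M}$ be the tensor product of copies of $\varphi_M$ rescaled to the sides of $Q$. Then $\|\chi_{Q,M}-1_Q\|_Q\lesssim M^{-1/2}$.

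**Lemma 6.** *Let $\alpha,\beta\in C_c^\infty(\operatorname{int}Q)$ and $0<\lambda\le1$. Suppose that their derivatives of order $j\le2$ have norm $\|\cdot\|_Q\lesssim\lambda^{-j}$. If $z_0\asymp z_1-z_0\asymp r$, then the device*
$$W=0,\qquad\Gamma=C\big(r^{-1}\|\alpha-\beta\|_Q+(\lambda r)^{-2}\big)$$
*sends $\alpha$ to $\beta$ at every $k\in I$, with phase $0$.*

*Proof.* Apply (3.1) to $u=(1-t(z))\Psi_k\alpha+t(z)\Psi_k\beta$, where $t$ is a smooth step at scale $r$. ∎

## 4. Splitting a narrow band in two

### 4.1. Two gratings

We move part of a beam sideways by converting it into an oblique wave and back.

Let $M$ be large. Let $Q\subset\{|y|\le M^{-15}\}$ be a box whose sides $\ell_i$ satisfy $\ell_i^2r\ge M^3$, and let it be bisected into boxes $Q_1,Q_2$. Put
$$\chi_1=\chi_{Q_1,M},\qquad\chi_2=\chi_1(\cdot-w).$$
Assume that $|w_i|\le\ell_i$, and that $\operatorname{supp}\chi_2$ lies in $Q_2$ at distance at least $\ell_i/(4M)$ from the faces normal to $e_i$, for every $i$.

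Let $r\le z_1<z_2\le2r$ and $k_0,k\in I$. Define
$$Z=z_2-z_1,\qquad L=M^{-8}Z,\qquad\Omega=\frac{M^{14}}Z,\qquad\theta=\frac{|w|z_2}Z,\qquad\nu=\frac{(k_0-k)\theta^2}2,$$
and assume
$$\max\{|k-k_0|,\ \theta,\ Z/r\}\le M^{-15},\qquad\theta^2Z\ge M^{29},\qquad|\nu|\le\Omega.\tag{4.1}$$

Let $P_1=(z_1,z_1+L)$ and $P_2=(z_2-L,z_2)$. Let $g_j\in C_c^\infty(P_j)$, with $|g_j|$ also smooth. Let $v:[z_1,z_2]\to\mathbb C^3$ be smooth and constant near each endpoint, with $v_3=0$ there. Assume that the derivatives of order $m=0,1,2$ of $v$, $g_j/\Omega$ and $|g_j|/\Omega$ are $O(\Omega^m)$.

**Lemma 7.** *Suppose that $v$ satisfies*
$$iv_1'=\bar g_1v_3,\qquad iv_2'=\bar g_2v_3,\qquad iv_3'=\nu v_3+g_1v_1+g_2v_2\tag{4.2}$$
*up to an error $O(\Gamma_0(z))$, where*
$$\Gamma_0=\frac1{MZ}+\frac{1_{P_1\cup P_2}}{ML}.$$
*Then there is a device over $Q$ on $[z_1,z_2]$, independent of $k$ and $v$, with $W\lesssim\Omega$ and $\Gamma=C\Gamma_0$, that sends*
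$$v_1(z_1)\chi_1+v_2(z_1)\chi_2\quad\text{to}\quad v_1(z_2)\chi_1+v_2(z_2)\chi_2$$
*at $k$. Its phase is $-2\int(|g_1|+|g_2|)\,dz$, its size is $O(\Omega)$, and its loss is $O(1/M)$.*

*Proof.* Write $\epsilon=M^{-15}$. Then $\epsilon\Omega=1/(MZ)$ and $\Omega\le\epsilon\theta^2$.

*The oblique wave.* Let $h=-wz_1z_2/Z$, and put
$$S_0=|x|,\qquad S_h=|x-(h,0)|,\qquad\chi_3(x)=\chi_1\Big(y-\frac hz+\frac h{z_1}\Big).$$
The function $z^{-n/2}\chi_3$ is homogeneous of degree $-n/2$ about $(h,0)$, so $T_{S_h}$ annihilates it.

We have $\chi_3=\chi_1(y-t(z)w)$, where $t$ increases from $0$ to $1$ and $t'\lesssim1/Z$. Hence $\chi_3$ is supported over $Q$. For $z\in P_j$ it is supported over $Q_j$, and
$$\Omega|\chi_3-\chi_j|\lesssim\Omega\,\frac{ML}Z=\frac1{ML}.\tag{4.3}$$

*Phases.* Put $\psi=k_0(S_h-S_0)$ and $\Phi_m=kS_0+m\psi$. Since $\nabla S_0$ and $\nabla S_h$ are unit vectors,
$$|\nabla\Phi_m|^2-k^2=mk_0(mk_0-k)\,|\nabla S_h-\nabla S_0|^2 .$$
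These vectors are the normalizations of $(y,1)$ and $(y-h/z,1)$. Also $|y|\le\epsilon$ and $|h|/z=\theta(1+O(\epsilon))$. Therefore
$$|\nabla\Phi_m|^2-k^2=D_m(1+O(\epsilon)),\qquad D_m=mk_0(mk_0-k)\theta^2.\tag{4.4}$$
Here $D_0=0$, $D_1=2k_0\nu$, and $D_{-1}\asymp D_2\asymp\theta^2$. Moreover $\partial_zS_0$ and $\partial_zS_h$ both equal $1+O(\epsilon)$.

*Potential and approximate solution.* Put
$$G=2k_0\big(g_1(z)1_{Q_1}(y)+g_2(z)1_{Q_2}(y)\big),\qquad\mu=2(|g_1|+|g_2|),$$
$$W=2k_0\mu(z)1_Q(y)+Ge^{i\psi}+\bar Ge^{-i\psi}\ \ge0 .$$
Replace $v$ by $v\exp(-i\int_{z_1}^z\mu)$. This adds $\mu v$ to the right side of (4.2) and accounts for the stated phase. Define $u=\sum_{m=-1}^2b_me^{i\Phi_m}$, where
$$b_0=z^{-n/2}(v_1\chi_1+v_2\chi_2),\quad b_1=z^{-n/2}v_3\chi_3,\quad b_{-1}=-\frac{\bar Gb_0}{D_{-1}},\quad b_2=-\frac{Gb_1}{D_2}.$$
By the support properties,
$$\bar Gb_0=2k_0z^{-n/2}(\bar g_1v_1\chi_1+\bar g_2v_2\chi_2),\qquad Gb_1=2k_0z^{-n/2}(g_1+g_2)v_3\chi_3.$$
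Thus $u$ is smooth, and it has the required form near both ends of the slab.

*Derivative bounds.* Each $b_m$ is a sum of at most two terms $z^{-n/2}p(z)\chi_j$ with $|p^{(l)}|\lesssim B\Omega^l$ for $l\le2$. Here $B=1$ for $m=0,1$, and $B=\Omega/\theta^2\le\epsilon$ for $m=-1,2$.

Direct differentiation gives
$$\nabla S_h\cdot\nabla y=-\frac h{zS_h},\qquad\nabla S_0\cdot\nabla\Big(y-\frac hz\Big)=\frac h{zS_0}.$$
The $i$th components of these vectors are $O(\ell_i/Z)$. So the derivative of any $\chi_j$ along $\nabla S_0$ or $\nabla S_h$ is $O(M/Z)=O(\Omega)$.

Each ordinary $x$-derivative of $z^{-n/2}\chi_j$ costs at most $CM/(r\min\ell_i)$. The square of this quantity is $O(1/(Mr))=O(\epsilon\Omega)$. Since also $\Omega\le\epsilon$, we obtain
$$|T_{S_0}b_m|+|T_{S_h}b_m|\lesssim B\Omega z^{-n/2},\qquad|\Delta b_m|\lesssim B\epsilon\Omega z^{-n/2}.\tag{4.5}$$

*The error.* Expand $(-\Delta+W-k^2)u$ using (3.1), (4.4), (4.5) and $T_{\Phi_m}=(k-mk_0)T_{S_0}+mk_0T_{S_h}$. The coefficients of $e^{i\Phi_m}$ for $m=-2,-1,2,3$ are $O(\epsilon\Omega z^{-n/2})$. For $m=-1,2$ this uses the definitions of $b_{-1}$ and $b_2$.

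Up to errors of the same size, the coefficients for $m=0$ and $m=1$ are $2k_0z^{-n/2}$ times, respectively,
$$\sum_{j=1,2}\big[(-iv_j'+\mu v_j)\chi_j+\bar g_jv_3\chi_3\big]\qquad\text{and}\qquad(-iv_3'+\mu v_3+\nu v_3)\chi_3+\sum_{j=1,2}g_jv_j\chi_j .$$
By (4.3) and the equations for $v$, both are $O(\Gamma_0)$. All terms are supported over $Q$, so these pointwise bounds give the required bounds on $|\cdot|_z$. ∎

### 4.2. The splitter

**Lemma 8.** *Let $M$ be large, $M\le M'\le2M$, and $[k_0-\delta,k_0+\delta]\subset I$. Let $Q\subset\{|y|\le M^{-50}\}$ be a box whose sides satisfy*
$$M^{31}\delta\ell_1^2\le\ell_i^2\le\ell_1^2\qquad(1\le i\le n).\tag{4.6}$$
*Put $r=(M^{16}\delta\ell_1^2)^{-1}$, and let $\frac32r\le r'\le8r$. Bisect $Q$ in any coordinate direction into $Q_-$ and $Q_+$.*

*There is a device over $Q$ on $[r,r']$, of size $O(M^{46}/r)$ and loss $O(M^{-1/2})$, which sends*
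$$\chi_{Q,M}\ \text{ to }\ \sqrt2\,\chi_{Q_\pm,M'}\qquad\text{whenever}\quad 8\delta/M\le\pm(k-k_0)\le\delta.$$
*The function $\Gamma$ and the phase $\vartheta(k)$ do not depend on the position of $Q$, and $\Gamma$ does not depend on $k_0$.*

*Proof.* By (4.6), $\delta\le M^{-31}$ and $\ell_j^2r\ge M^{15}$ for all $j$. Let $i$ be the direction of bisection, so that $Q_+=Q_-+\ell_ie_i/2$. We apply Lemma 7 twice.

*Step 1: merging the two halves.* Take
$$Q_1=Q_-,\qquad Q_2=Q_+,\qquad w=\ell_ie_i/2,\qquad z_2=1.2r,\qquad Z=M^{-15}r.$$
Then
$$\theta\lesssim M^{-35},\qquad\theta^2Z=0.36\,\ell_i^2rM^{15}\ge M^{29},\qquad|\nu|Z\le\delta\ell_1^2rM^{15}=1/M.$$
So (4.1) holds, and the term $\nu v_3$ in (4.2) is an admissible error.

Take $g_j=i\gamma_j$, where $\gamma_j$ is a real bump of constant sign at scale $L$, with $\int\gamma_1=\pi/2$ and $\int\gamma_2=-\pi/4$. Without the term $\nu v_3$, the system (4.2) rotates $(v_j,v_3)$ through the angle $\int\gamma_j$ on $P_j$. It therefore maps
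$$(1,1,0)\mapsto(0,1,1)\mapsto(0,\sqrt2,0).$$
The resulting device sends $\chi_{Q_-,M}+\chi_{Q_+,M}$ to $\sqrt2\chi_{Q_+,M}$.

*Step 2: moving half of the band back.* Take
$$Q_1=Q_+,\quad Q_2=Q_-,\quad w=-\frac{\ell_i}2e_i+\frac{\ell_1}{4M}e_1,\quad z_2=1.3r,\quad Z=\frac{\delta|w|^2z_2^2}{2M^{14}}.$$
The second term in $w$ ensures that $\ell_1/(4M)\le|w|\le\ell_1$, however small $\ell_i$ is. It follows that
$$M^{-32}\lesssim Z/r\lesssim M^{-30},\qquad\theta\lesssim M^{-18},\qquad\theta^2Z=2M^{14}/\delta,\qquad\nu=\kappa\Omega,$$
where $\kappa=(k_0-k)/\delta$. Thus (4.1) holds and $\Omega\lesssim M^{46}/r$.

Parametrize each $P_j$ affinely by $s\in(0,1)$. Put $\Lambda=\Omega L=M^6$ and
$$g_j=\Omega\,\varphi_M(s)e^{-i\Lambda s^2}.$$
On $P_j$, the vector $Y=(v_j,e^{i\Lambda s^2}v_3)$ should solve
$$i\frac{dY}{ds}=\Lambda\mathsf H(s)Y,\qquad\mathsf H=\begin{pmatrix}0&\varphi_M\\ \varphi_M&\kappa-2s\end{pmatrix}.$$
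For $8/M\le|\kappa|\le1$, the eigenvalue gap $((\kappa-2s)^2+4\varphi_M^2)^{1/2}$ is at least $1/M$.

Let $e=(\cos\phi,\sin\phi)$ be a smooth branch of eigenvectors, with eigenvalue $\lambda$. Let $e^\perp=(-\sin\phi,\cos\phi)$ have eigenvalue $\lambda^\perp$. The gap bound and $\|\mathsf H^{(l)}\|\lesssim M^l$ give, for $1\le l\le3$,
$$|\phi^{(l)}|\lesssim M^{2l},\qquad\big|\partial_s^l(\lambda^\perp-\lambda)^{-1}\big|\lesssim M^{2l+1}.$$
Set
$$Y=e^{-i\Lambda\int_0^s\lambda}\,(e+p),\qquad p=\frac{i\phi'e^\perp}{\Lambda(\lambda^\perp-\lambda)}.$$
Then $|p^{(l)}|\lesssim M^{2l-3}$ for $l\le2$, and substitution gives
$$|iY'-\Lambda\mathsf HY|=|p'|\lesssim1/M.$$
In the variable $z$ this error is $O(1/(ML))$, and the derivative bounds required in Lemma 7 hold. Near $s=0$ and $s=1$ we have $p=0$, and $Y$ is an exact solution. It therefore joins smoothly to the exact solution of (4.2) between $P_1$ and $P_2$.

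Now $\mathsf H(0)=\operatorname{diag}(0,\kappa)$ and $\mathsf H(1)=\operatorname{diag}(0,\kappa-2)$, and the eigenvalues never cross. Start from $v=(\sqrt2,0,0)$.

- If $\kappa<0$, the branch starting at $(1,0)$ ends at $\pm(1,0)$. The whole amplitude stays in $v_1$.
- If $\kappa>0$, the branches exchange the two coordinate axes. The whole amplitude passes to $v_3$ on $P_1$, and then to $v_2$ on $P_2$.

Up to a phase, the output is thus $\sqrt2\chi_{Q_+,M}$ for $k>k_0$, and $\sqrt2\chi_{Q_+,M}(\cdot-w)$ for $k<k_0$.

*Step 3: the remaining slabs.* Apply Lemma 6 before, between and after the two devices, with smoothness scale $\min\ell_j/M$. Before them, change $\chi_{Q,M}$ into $\chi_{Q_-,M}+\chi_{Q_+,M}$. After them, change the output into $\sqrt2\chi_{Q_\pm,M'}$. Each change has norm $O(M^{-1/2})$, so the added loss is $O(M^{-1/2}+M^{-13})$.

The functions $g_j$ and $v$, and hence the phases, were defined without reference to the position of $Q$. The error bounds depend neither on that position nor on $k_0$. ∎

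## 5. The first splitting

Lemma 8 requires a narrow band. We obtain the initial subdivision of $I$ from the equation
$$2ik\,v_s=-v_{\xi\xi}+U(s,\xi)v,\qquad\xi\in\mathbb T=\mathbb R/\mathbb Z.\tag{5.1}$$
No quantitative bound on $U$ will be needed.

**Lemma 9.** *Let $M$ be large. Divide $I$ into $K$ equal intervals $B_1,\dots,B_K$, and put $f_l(\xi)=\sqrt K\varphi_M(K\xi-l+1)$ for $0\le\xi\le1$. There are $T>0$, a smooth $U\ge0$ on $[0,T]\times\mathbb T$, and a bounded $\varrho\ge0$ with $\int_0^T\varrho\lesssim1/M$, such that the following holds for all $k$ outside a set of measure at most $1/M$.*

*If $k\in B_l$, there is a smooth $v$, equal to $1$ near $s=0$ and to $e^{i\vartheta(k)}f_l$ near $s=T$, with*
$$\|v(s)\|_{L^2(\mathbb T)}\le1,\qquad\|2ikv_s+v_{\xi\xi}-Uv\|_{L^2(\mathbb T)}\le\varrho(s).$$
*Each derivative of $v$ is bounded uniformly in $k$.*

*Proof.* Put $\tau=1/(2k)$. Consider the operators on $L^2(I\times\mathbb T)$ that act, for each $k$, as a measurable phase $e^{i\vartheta(k)}$ times the propagator of (5.1). Here the final time and the bounded real potential $U$ are independent of $k$.

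Let $\mathcal G$ be the strong closure of these operators in the unitary group. It is a semigroup. It contains $e^{i\tau s\partial_\xi^2}$ for $s\ge0$. Using the potential $-F/s$ for a time $s\to0$, we see that it contains $e^{i\tau F(\xi)}$ for every bounded real $F$.

*Step 1: $\mathcal G$ contains all unimodular multipliers.* Let $\mathcal P$ be the set of real polynomials $p$ such that $e^{ip(\tau)F(\xi)}\in\mathcal G$ for every bounded real $F$. It is a vector space containing $\tau$. For $p\in\mathcal P$ and smooth real $\phi$,
$$e^{-ip\phi/\sqrt s}\,e^{i\tau s\partial_\xi^2}\,e^{ip\phi/\sqrt s}=\exp\big(i\tau(\sqrt s\,\partial_\xi+ip\phi')^2\big)\longrightarrow e^{-i\tau p^2(\phi')^2}$$
strongly as $s\to0$. Indeed, for each $k$ the generators converge on the common core $C^\infty(\mathbb T)$.

Every bounded $F\ge0$ is a bounded a.e. limit of functions $(\phi')^2$. To see this, change the sign of $\sqrt F$ on an interval so that its mean vanishes, and mollify. Adding a constant to $F$ changes $e^{-i\tau p^2F}$ only by a phase depending on $k$. Hence $\tau p^2\in\mathcal P$.

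By polarization, $\tau pq\in\mathcal P$ for all $p,q\in\mathcal P$. So $\mathcal P$ contains all odd polynomials, and these are dense in the continuous functions on $\tau(I)\subset(0,\infty)$. Taking products and limits, we get $e^{iF(k,\xi)}\in\mathcal G$ for every bounded real $F$.

By the Trotter product formula, $\mathcal G$ then contains the propagators of (5.1) with *$k$-dependent* potentials that are smooth in $(s,\xi)$, uniformly in $k$.

*Step 2: reaching the target.* Choose strictly positive smooth unit vectors $\tilde f_l$ with $\|\tilde f_l-f_l\|\lesssim1/M$. For $k\in B_l$, put
$$D(s,\xi)=1-t(s)+t(s)\tilde f_l(\xi)^2,$$
where $t$ is a smooth step from $0$ to $1$, constant near the endpoints. Since $\int D_s\,d\xi=0$, there is a unique periodic $\Theta$ of mean zero with $(D\Theta_\xi)_\xi=-kD_s$. It vanishes near the endpoints. The function $\sqrt De^{i\Theta}$ goes from $1$ to $\tilde f_l$, and it solves (5.1) with the real, $k$-dependent potential
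$$-2k\Theta_s-\Theta_\xi^2+(\sqrt D)_{\xi\xi}/\sqrt D .$$

By Step 1 and Chebyshev's inequality, some $k$-independent $U$ therefore has the following property outside a set of $k$ of measure $1/M$: the solution $v^0$ with $v^0(0)=1$ satisfies
$$\|v^0(T)-e^{i\vartheta(k)}f_l\|\lesssim1/M.$$
By Duhamel's formula we may take $U$ smooth. Adding a constant makes $U\ge0$ and changes only $\vartheta$.

*Step 3: exact endpoint values.* Let $v^1$ solve (5.1) with $v^1(T)=e^{i\vartheta(k)}f_l$. By unitarity, $\|v^0(s)-v^1(s)\|\lesssim1/M$ for all $s$. A smooth convex interpolation from $v^0$ to $v^1$ therefore has integrated error $O(1/M)$.

Finally, reparametrize $s$, with bounded derivative, on two very short end intervals so that the function is constant near $s=0$ and $s=T$. This adds arbitrarily little to the integrated error, uniformly in $k$. ∎

## 6. A reflector for a narrow band

**Lemma 10.** *Let $B\subset I$ be an interval of length $2\delta$. Suppose that $\delta$ is small, $R$ is large, and $\delta R\ge\log^2R$. There is a potential $q_B$ supported in $[2R,3R]$, with*
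$$0\le q_B\lesssim\sqrt{\delta/R}\,\log R,$$
*and with the following property. For $k\in B$ outside a set of measure $O(\delta/\log R)$, there is a real $F_k\in H^2_{\rm loc}(\mathbb R)$ such that*
$$F_k(t)=\cos(kt+\phi(k))\quad(t\le2R),\qquad F_k(t)=0\quad(t\ge3R),$$
$$\int_{2R}^{3R}F_k^2\le R\log R,\qquad\|-F_k''+(q_B-k^2)F_k\|_{L^2}\le R^{-1}.$$
*The function $\phi$ is measurable.*

*Proof.* Let $N=\lfloor\sqrt{\delta R}/\log R\rfloor$ and $\mu=8k_+\delta/N$. Divide $B$ into $N$ equal intervals with centres $k_l$, and divide $[2R,3R]$ into $N$ equal intervals $P_l$. On $P_l$ put
$$q_B(t)=2\mu+2\mu\cos\Big(2t\sqrt{k_l^2-2\mu}\Big).$$
Then $q_B$ has the stated size. Also $q_B\lesssim\delta$ and $\mu|P_l|\gtrsim\log^2R$.

Let $h_0=-d^2/dt^2$ and $h=h_0+q_B$. Let $\psi_k$ be the scattering solution of $h\psi_k=k^2\psi_k$ incident from the left, so that $\psi_k=e^{ikt}+c(k)e^{-ikt}$ for $t\le2R$. Let $\Pi$ be the spectral projection of $h$ onto $\{k^2:k\in B\}$, and let $\lambda=k_0^2+i\delta$, where $k_0$ is the centre of $B$. The eigenfunction expansion gives
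$$\int_B\|\psi_k\|^2_{L^2(2R,3R)}dk\le2\pi\|\Pi1_{[2R,3R]}\|_{HS}^2\le2\pi\|\Pi(h_0-\lambda)\|^2\,\|(h_0-\lambda)^{-1}1_{[2R,3R]}\|_{HS}^2 .$$
The right side is $O(\delta^2\cdot R/\delta)$. Hence $\|\psi_k\|^2_{L^2(2R,3R)}\le R\log R$ outside a set of measure $O(\delta/\log R)$.

Fix such a $k$, lying in the $l$th subinterval of $B$. Then $|k^2-k_l^2|\le\mu/4$. Let $h_l$ be the periodic operator on $\mathbb R$ that agrees with $h$ on $P_l$. It is a Mathieu operator, whose first gap has endpoints $k_l^2\pm\mu+O(\mu^2)$. Thus $\|(h_l-k^2)^{-1}\|\le2/\mu$.

Let $P'\subset P''\subset P_l$ be intervals concentric with $P_l$, where $P''$ extends $P'$ by $2D/\mu$ on each side. Take a cutoff $\chi$ at scale $D/\mu$ that equals $1$ on $P'$ and is supported within distance $D/\mu$ of $P'$. The differential equation gives $\|\psi_k'\|_{L^2(\operatorname{supp}\chi)}\lesssim\|\psi_k\|_{L^2(P'')}$. Therefore
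$$\|\psi_k\|_{L^2(P')}\le\frac2\mu\|2\chi'\psi_k'+\chi''\psi_k\|\le\frac CD\|\psi_k\|_{L^2(P'')}.$$
Fix $D\ge2C$. This estimate can be iterated at least $c\log^2R$ times inside $P_l$. For large $R$, the $H^1$ norm of $\psi_k$ on the central unit interval of $P_l$ is consequently at most $R^{-2}$.

Write $c(k)=|c(k)|e^{-2i\phi(k)}$. Define $F_k$ by cutting off $\operatorname{Re}(e^{i\phi(k)}\psi_k)/(1+|c(k)|)$ smoothly to zero across that unit interval. ∎

## 7. Proof of Proposition 3

### 7.1. Parameters

Put $M_j=(j+j_0)^3$. Choose $j_0$ so large that the preceding lemmas apply and
$$\sum_{j\ge0}M_j^{-1/2}\le\varepsilon,\qquad(M_{j+1}/M_j)^{31}\le4/3 .$$
Choose $K$ so large that $\delta_0=|I|/(2K)$ satisfies $M_0^{31}\delta_0\le1/16$. Put
$$\delta_j=2^{-j}\delta_0,\qquad q_j=M_j^{31}\delta_j.$$
The sequence $q_j$ decreases. Fix $T$ and $U$ from Lemma 9, with $M=M_0$ and this $K$. All these choices depend only on $\varepsilon$, $d$ and $I$.

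The last parameter is a large integer $J$, and $o(1)$ refers to $J\to\infty$. Put
$$p=J^{-152},\qquad Q_*=[0,Jp]^n,\qquad\chi_*=\chi_{Q_*,M_0}.$$
For large $J$ we have $Q_*\subset\{|y|\le M_J^{-50}\}$.

### 7.2. The tree of channels

Tile $Q_*$ by cubes of side $p/K$. These are the boxes of generation $0$. Label a cube by the band $B_l$ if $y_1/p\in[(l-1)/K,l/K]$ modulo $1$ on it.

All boxes of generation $j$ will have the same sides $\ell_i=\ell_i(j)$. To pass to generation $j+1$, bisect them all in one direction, chosen by the following rule:

> If some $i\ge2$ has $\ell_i^2\ge4q_j\ell_1^2$, bisect in such a direction. Otherwise bisect in direction $1$.

Label the halves $Q_-$ and $Q_+$ by the lower and upper halves of the parent's band. The bands of generation $j$ have length $2\delta_j$. The boxes with a given label fill a fraction $(2^jK)^{-1}$ of $Q_*$.

By induction,
$$q_j\ell_1(j)^2\le\ell_i(j)^2\le\ell_1(j)^2\qquad\text{for all }i,$$
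which is (4.6). Indeed, the rule preserves the lower bounds, and direction $1$ is bisected only when all other sides are shorter than $\ell_1/2$.

Put
$$r_j=\big(M_j^{16}\delta_j\ell_1(j)^2\big)^{-1},\qquad R=r_J .$$
Then $\frac32\le r_{j+1}/r_j\le8$ and $r_0\asymp_\varepsilon p^{-2}$. For large $J$,
$$\log r_j\gtrsim j+j_0,\qquad\log R\asymp J,\qquad\delta_JR\ge M_J^{-16}p^{-2}\ge\log^2R.\tag{7.1}$$

We claim that
$$\ell_1(J)\gtrsim_\varepsilon p\,M_J^{-31/2}\,2^{-J(3-n)_+/(2n)}.\tag{7.2}$$
This is clear if direction $1$ is never bisected. Otherwise, let $j<J$ be the last generation at which it is. Then $\ell_1(J)=\ell_1(j)/2$, and the rule gives
$$2^{-j}(p/K)^n=\prod_i\ell_i(j)\le\ell_1(j)^n(4q_j)^{(n-1)/2}.$$
This implies (7.2).

Let $\kappa_d=\min\{1,n/3\}=2\gamma_d-1$. By (7.2),
$$R\lesssim_\varepsilon M_J^{15}p^{-2}\,2^{J/\kappa_d}\lesssim_\varepsilon J^{349}\delta_J^{-1/\kappa_d}.$$
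Consequently
$$\sqrt{\delta_J/R}\,\log R\lesssim_\varepsilon R^{-\gamma_d}\log^{176}R.\tag{7.3}$$

### 7.3. The outgoing wave

Define $\rho$ by $1/(2\rho)=2/r_0+Tp^2$. Then $\rho\asymp_\varepsilon r_0\asymp_\varepsilon p^{-2}$, so $\rho\to\infty$. On $2\rho\le z\le r_0/2$ put
$$s=p^{-2}\Big(\frac1{2\rho}-\frac1z\Big)\in[0,T],\qquad\xi=\frac{y_1}p,\qquad\lambda=\frac1{pz}\asymp_\varepsilon p.$$
With $v$ from Lemma 9, define
$$W=\lambda^2U(s,\xi)1_{Q_*}(y),\qquad u=v(s,\xi)\Psi_k\chi_* .$$
We have $\partial_{x_1}\xi=\lambda$ and $\partial_zs=\lambda^2$. On the other hand,
$$\partial_z\xi=O(Jp\lambda),\qquad\nabla_x\chi_*=O_\varepsilon(\lambda/J),\qquad\nabla_x^2\chi_*=O_\varepsilon(\lambda^2/J^2),\qquad z/|x|=1+o(1).$$
Hence (3.1) gives, uniformly on the support of $u$,
$$(-\Delta+W-k^2)u=\lambda^2z^{-n/2}e^{ik|x|}\big[\chi_*(-2ikv_s-v_{\xi\xi}+Uv)+o(1)\big].$$
The cube $Q_*$ contains a whole number of periods, and $ds=\lambda^2dz$. We therefore have a device over $Q_*$ with $\Gamma=\lambda^2(\varrho(s)+o(1))$. Its size is $O_\varepsilon(1/\rho)$ and its loss is $O(\varepsilon)$. It sends $\chi_*$ to $\chi_*f_l(y_1/p)$ for the non-exceptional $k\in B_l$.

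Define the real profiles
$$\beta_{j,k}=(2^jK)^{1/2}\sum_Q\chi_{Q,M_j},$$
where the sum is over the boxes of generation $j$ whose band contains $k$. For large $J$, the profile $\chi_*f_l(y_1/p)$ differs from $\beta_{0,k}$ by $O(M_0^{-1/2})$ in $\|\cdot\|_{Q_*}$. Lemma 6, with smoothness scale $p/(KM_0)$, changes the former into the latter on $[r_0/2,r_0]$, with loss $O(\varepsilon)$.

For each $j<J$, place the device of Lemma 8 on $[r_j,r_{j+1}]$ over every box of generation $j$, tuned to the band labelling that box. Boxes with the same label produce the same phase, and all boxes have the same $\Gamma$. Together they form a device over $Q_*$ that sends $\beta_{j,k}$ to $\beta_{j+1,k}$. Its loss is $O(M_j^{-1/2})$, because the factor $(2^jK)^{1/2}$ exactly compensates for the fraction of $Q_*$ that is occupied. By (7.1), its size is $O(r_j^{-1}\log^{138}r_j)$. It excludes a fraction $8/M_j$ of $I$.

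Concatenation gives a device over $Q_*$ on $[2\rho,R]$ with loss $O(\varepsilon)$. For $k$ outside a set of measure $O(\varepsilon)$, it sends $\chi_*$ to $\beta_{J,k}$ with some phase $\vartheta(k)$. Let $u^+$ be the corresponding wave, continued to $0<z\le2\rho$ by $\Psi_k\chi_*$.

### 7.4. Reflection

By (7.1), Lemma 10 applies to every band $B$ of generation $J$. Over each box labelled $B$, put
$$W_a=q_B(|x|-a)\qquad(z\ge R).$$
For $z<R$, let $W_a$ be the potential already constructed. In the cone over $Q_*$, put $\Gamma=(R\log^2R)^{-1}$ for $R<z\le4R$.

Let $I'$ be the set of $k$ not excluded at any step. Then $|I\setminus I'|\lesssim\varepsilon+1/\log R$. For $k\in I'$, put $\zeta(k)=\phi(k)-\vartheta(k)$ and
$$u_*=\begin{cases}\operatorname{Re}\big(e^{i(\zeta(k)-ka)}u^+\big),&0<z\le R,\\[2pt] z^{-n/2}\beta_{J,k}(y)\,F_k(|x|-a),&z\ge R.\end{cases}$$
The two formulas agree near $z=R$ because $\beta_{J,k}$ is real. For $z\le2\rho$,
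$$u_*=z^{-n/2}\chi_*(y)\cos(k|x|+\zeta(k)-ka).$$

We now estimate the integral (2.1) for $u_*$, after adding $(\varepsilon/\rho)1_{\{\rho<|x|<3\rho\}}$ to $\Gamma$. This added term contributes $O(\varepsilon|Q_*|)$ to $\int\Gamma|u_*|^2$. Write $e_*=(-\Delta+W_a-k^2)u_*$.

*The region $|x|>\rho$, $z<2\rho$.* Here $|e_*|_z\lesssim(M_0/(Jp\rho))^2=o(1/\rho)$. So $\int\Gamma^{-1}|e_*|^2=o(|Q_*|)$.

*The region $2\rho\le z\le R$.* The potential is real, so taking the real part does not increase the error. By the definition of a device, the contribution to (2.1) is $O(|Q_*|\int\Gamma\,dz)=O(\varepsilon|Q_*|)$.

*The region $z\ge R$.* Put $b=z^{-n/2}\beta_{J,k}(y)$. Since $T_{|x|}b=0$,
$$e_*=b\,\big(-F_k''+(q_B-k^2)F_k\big)-F_k\,\Delta b .$$
On each sphere of radius comparable to $R$, the $L^2$ norm of $b$ is $O(|Q_*|^{1/2})$. That of $\Delta b$ is $O(|Q_*|^{1/2}M_J^{-13}/R)$, because $\ell_i(J)^2R\ge M_J^{15}$. By Lemma 10, the contribution to (2.1) is at most
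$$C|Q_*|\Big(\frac1{\log R}+\frac{\log^2R}R+\frac{\log^3R}{M_J^{26}}\Big)=o(|Q_*|).$$

Thus, for large $J$, the integral (2.1) for $u_*$ is $O(\varepsilon|Q_*|)$.

### 7.5. Covering the sphere

As $J\to\infty$, all but $o(1)$ of $S^n$ can be covered by disjoint rotated copies of the cone over $Q_*$. To see this, first cover nearly all of the sphere by finitely many disjoint small caps. On each cap use nearly isometric coordinates and a cubic grid of mesh slightly larger than $Jp$. Let $O_c$ denote the resulting rotations. There are $O(1/|Q_*|)$ of them.

Place a rotated copy of $W_a$ and of $\Gamma$ in each cone. The radial term $(\varepsilon/\rho)1_{\{\rho<|x|<3\rho\}}$ is included once, on the whole shell. Given $A$ with $\|A\|_{C^1}\le1$, put
$$u(x)=\sum_cA(O_ce_d)\,u_*(O_c^{-1}x).$$
The summands have disjoint supports, so (2.1) holds.

For $\rho<|x|<2\rho$, the function $u$ has the form required in (ii). On the $c$th cone, in its own coordinates,
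$$\tilde A=A(O_ce_d)(1+|y|^2)^{n/4}\chi_*(y).$$
Hence $\|A-\tilde A\|_{L^2}\lesssim M_0^{-1/2}+o(1)\lesssim\varepsilon$.

Finally, the size bounds in Section 7.3, Lemma 10 and (7.3) give
$$W_a+\Gamma\lesssim_\varepsilon|x|^{-\gamma_d}\log^{176}|x|.$$
Both functions vanish for $|x|<\rho$, and $\rho\to\infty$. So $W_a+\Gamma\le\varepsilon\omega$ for large $J$. This proves Proposition 3 and completes the proof of Theorem 1. ∎
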